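# Steklov Eigenfunctions on a Smooth Domain: Estimates, Nodal Sets and Analyticity of the Boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Steklov analogue of Yau's conjecture predicts that the nodal set of an eigenfunction has measure comparable to its eigenvalue $\sigma$. For bounded domains of $\mathbb R^d$, $d\ge2$, with $C^\infty$ boundary, we prove the upper half of this prediction and disprove the lower half. The lower bound fails on *every* such domain whose boundary is not real analytic; in the plane it therefore holds exactly for analytic boundaries. The cause is a theorem of Cauchy–Hadamard type: exponential decay of the eigenfunctions at one interior point forces the boundary to be analytic. For simply connected planar domains we also find the correct lower bound. The ratio of the nodal length to $\log\sigma$ tends to infinity, and it may do so arbitrarily slowly along a subsequence.

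**Littoral** n. the strip of land or water that runs along a shore.

## 1. Introduction

Yau conjectured that the nodal set of a Laplace eigenfunction has hypersurface measure comparable to its frequency. Donnelly and Fefferman [5] proved this for real-analytic metrics. Logunov [17] established the lower bound for all smooth metrics, and Logunov, Malinnikova, Nadirashvili and Nazarov [18] established the upper bound for Dirichlet eigenfunctions of Euclidean $C^1$ domains.

Steklov eigenfunctions are harmonic, and their eigenvalue $\sigma$ enters only through the boundary condition $\partial_\nu u=\sigma u$. Girouard and Polterovich [10, Open Problem 11] asked for a proof that, whenever the boundary is smooth, the interior nodal set $Z(u)$ satisfies
$$c\,\sigma\le \mathcal H^{d-1}(Z(u))\le C\sigma. \tag{1.1}$$
In the real-analytic case, Polterovich, Sher and Toth [19] proved both inequalities on surfaces, and Zhu [24] proved the upper one in all dimensions. Without analyticity, Sogge, Wang and Zhu [21] obtained the lower bound $c\sigma^{(2-d)/2}$. The work closest to ours is that of Decio [4], who showed for Euclidean $C^2$ domains that
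$$c\le\mathcal H^{d-1}(Z(u))\le C\sigma\log(\sigma+e).$$
These are the best bounds known to us, also for $C^\infty$ domains. Bruno and Galkowski [2] found analytic planar domains in which eigenfunctions of high order oscillate slowly in part of the interior. The survey [3] gives further history.

Our starting point comes from a different subject. Gustafsson, Putinar, Saff and Stylianopoulos [11] study Bergman polynomials by viewing their values at a point as the Fourier coefficients of the reproducing kernel. These values decay geometrically only if the kernel continues analytically across the boundary. When it does not, a subsequence of the polynomials fails to be exponentially small inside, and most of their zeros move to the boundary [11, Corollaries 3.1 and 6.1].

We carry this argument over to the Steklov problem. It rests on three facts:

1. The values of the eigenfunctions at a point are the Fourier coefficients of the Poisson kernel.
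2. Exponential decay of these coefficients forces the boundary to be analytic.
3. A nodal set of measure comparable to $\sigma$ requires the eigenfunction to be exponentially small inside.

The first is immediate. The second is a converse to a conjecture of Hislop and Lutzer [12], which was proved in [19] and [7]. The third follows from an upper estimate that also proves the right-hand inequality in (1.1). Together they show that the left-hand inequality fails as soon as the boundary is non-analytic at a single point.

Sections 2 and 3 fix the notation and collect known results. Our results are stated in Section 4 (growth estimates) and Section 5 (nodal sets). Section 6 treats simply connected planar domains, where the extent of the failure can be found exactly. All proofs are in Section 7.

## 2. Basic concepts

### 2.1. General notations and definitions

Throughout, $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded connected open set with $C^\infty$ boundary $\Gamma$ and outer unit normal $\nu$. We write $\rho(x)=\operatorname{dist}(x,\Gamma)$, and $\pi(x)$ for the nearest point of $\Gamma$. Both are smooth in a collar of $\Gamma$ in $\overline\Omega$.

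We fix a point $x_0\in\Omega$, a ball $B_0\Subset\Omega$ centered at $x_0$, an exponent $\alpha\in(0,1)$, and a sufficiently small radius $r_0=r_0(\Omega)$. Positive constants $c,C$ may change from line to line. They depend on these data but not on the eigenfunction.

Eigenfunctions are real-valued. We put $Z(u)=\{x\in\Omega:u(x)=0\}$, write $|Z|=\mathcal H^{d-1}(Z)$, and set
$$m(x,r)=\sup_{B(x,r)\cap\Omega}|u|,\qquad L(u)=1+\log\frac{\sup_\Omega|u|}{\sup_{B_0}|u|}.$$
Thus $L(u)$ measures how much $u$ is damped in the interior.

### 2.2. Steklov eigenfunctions and the Poisson kernel

Let $\Lambda$ be the Dirichlet-to-Neumann operator of $\Omega$, with eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$. Let $\{u_j\}$ be any orthonormal basis of $L^2(\Gamma)$ consisting of eigenfunctions, extended harmonically to $\Omega$. The letter $u$ denotes an arbitrary eigenfunction with eigenvalue $\sigma\ge\sigma_1$.

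Weyl's law gives $\sigma_j\asymp j^{1/(d-1)}$. Since $\Lambda$ is elliptic of order one,
$$\|f\|_{C^{1,\alpha}(\Gamma)}\le C\|(1+\Lambda)^{d+2}f\|_{L^2(\Gamma)},\qquad c\le\sup_\Omega|u_j|\le C(1+\sigma_j)^{d+2}. \tag{2.1}$$

Let $G>0$ be the Green function with pole $x_0$. The Poisson kernel $P=|\nabla G|$ is smooth and positive on $\Gamma$, and it reproduces values at $x_0$. Hence
$$P=\sum_{j\ge0}u_j(x_0)\,u_j\quad\text{in }L^2(\Gamma). \tag{2.2}$$

### 2.3. Boundary cubes

Put $b=10d$ and fix a small $\ell_0\le r_0/b$. Cover $\Gamma$ by finitely many images of cubes of side $\ell_0$ under smooth charts. Each chart is defined on the tripled cube and distorts distances by a factor of at most $2$.

A *boundary cube* $Q$ is the image of a subcube of one of these cubes. We denote its side by $\ell$ and its center by $x_Q$, so that $\Gamma\cap B(x_Q,\ell/4)\subset Q$. Its *box* and its *doubling index* are
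$$\widehat Q=\{x\in\Omega:\rho(x)\le\ell,\ \pi(x)\in Q\},\qquad N(Q)=1+\sup_{x\in Q,\ 0<r\le b\ell}\log\frac{m(x,2r)}{m(x,r)}.$$
The index does not increase on passing to a subcube.

## 3. Preliminaries

### 3.1. Local estimates

Let $h\not\equiv0$ be bounded and harmonic in $B(x,4r)$, and let $M_t=\sup_{B(x,t)}|h|$. We use the three-ball inequality and the standard nodal estimate [5, 16]:
$$M_{2r}\le C M_r^{c}M_{4r}^{1-c}, \tag{3.1}$$
$$|Z(h)\cap B(x,r)|\le Cr^{d-1}\Big(1+\log\frac{M_{4r}}{M_r}\Big). \tag{3.2}$$

After rescaling a ball of radius $\min(r,1/\sigma)$ to unit size, the Steklov condition becomes a Robin condition with coefficient at most one. Local elliptic estimates [9] therefore give, for $x\in\overline\Omega$, $0<r\le 64r_0$ and $k\ge0$,
$$|u(x)|^2\le C(\sigma+1/r)^{d}\int_{B(x,r)\cap\Omega}u^2,\qquad |\nabla^ku(x)|\le C_k(\sigma+1/r)^k\,m(x,r). \tag{3.3}$$

By the Schauder theory of the Robin problem, $\Lambda+w$ is an isomorphism of $C^{2,\alpha}(\Gamma)$ onto $C^{1,\alpha}(\Gamma)$ for every smooth $w>0$.

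### 3.2. Analytic boundaries

**Theorem 3.1.** *Suppose that $\Gamma$ is real analytic.*

(a) ([19] for $d=2$; [7] in general.) *For every compact $E\subset\Omega$ there are $c,C>0$ such that $\sup_E|u_j|\le Ce^{-c\sigma_j}$.*

(b) ([19].) *If $d=2$, then* (1.1) *holds.*

## 4. Growth estimates

Our first theorem is the Steklov counterpart of [11, Corollary 3.1].

**Theorem 4.1.** *The following are equivalent:*

(i) *$\Gamma$ is real analytic;*

(ii) $\limsup_{j\to\infty}|u_j(x_0)|^{1/\sigma_j}<1$;

(iii) $\liminf_{j\to\infty}L(u_j)/\sigma_j>0$.

The new implication is (ii)$\Rightarrow$(i). That regularity of the Poisson kernel improves the boundary goes back to Kinderlehrer and Nirenberg [13]. Here, however, the regularity of $P$ is measured by powers of $\Lambda$, an operator that itself depends on the unknown boundary. We estimate the two together, using a variant of Angenent's parameter trick [1].

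The next two estimates are local. Their essential feature is that the eigenvalue appears only multiplied by the radius.

**Proposition 4.1.** *For $x\in\Gamma$ and $0<r\le R\le r_0$,*
$$\log\frac{m(x,2r)}{m(x,r)}\le C\Big(\log\frac{m(x,64R)}{m(x,R)}+\sigma R+1\Big).$$

**Proposition 4.2.** *There are $c_1,\beta\in(0,1)$ such that, for $x\in\Gamma$ and $0<\ell\le r_0$,*
$$m(x,c_1\ell)\le Ce^{C\sigma\ell}\,m(x,\ell)^{1-\beta}\min(\varepsilon_1,\varepsilon_2)^\beta,$$
*where*
$$\varepsilon_1=\sup_{B(x,\ell)\cap\Omega\cap\{\rho\ge c_1\ell\}}|u|,\qquad \varepsilon_2=\sup_{B(x,\ell)\cap\Gamma}\big(|u|+\ell|\nabla u|\big).$$

Proposition 4.1 uses the frequency function of Garofalo and Lin [8], weighted as in Kukavica [14] and Zhu [23]. Proposition 4.2 is an inequality of the kind found by Lebeau and Robbiano [15]. We prove it directly by pairing two weights, a device of Fursikov and Imanuvilov [6]. The two propositions contain the following bounds; for the second, compare [22].

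**Corollary 4.1.** *We have $L(u)\le C\sigma$, and $N(Q)\le C\sigma$ for every boundary cube $Q$.*

## 5. Asymptotic behavior of nodal sets

### 5.1. General statements

**Theorem 5.1.** *There is $\vartheta\in(0,1)$ such that every nonconstant eigenfunction satisfies*
$$|Z(u)|\le C\,\sigma^{1-\vartheta}L(u)^{\vartheta}.$$
*In particular, $|Z(u)|\le C\sigma$.*

**Theorem 5.2.** *If $\Gamma$ is not real analytic, then for every orthonormal basis of eigenfunctions*
$$\liminf_{j\to\infty}\frac{|Z(u_j)|}{\sigma_j}=0 .$$

Both theorems depend on the fact that a thin collar carries little of the nodal set.

**Proposition 5.1.** *There is $\gamma\in(0,1)$ such that, if $\sup_\Omega|u|=1$ and $0<\delta\le\ell_0$, then*
$$|Z(u)\cap\{\rho\le\delta\}|\le C+C\min\Big\{\sigma\delta^\gamma,\ \ \sigma\delta+\sup_{x\in\Gamma}\log\frac1{m(x,\delta)}\Big\}.$$

Its proof follows the scheme of Logunov's hyperplane lemma [17] in the form used in [18], which Decio [4] brought to the Steklov problem. Propositions 4.1 and 4.2 allow us to run this scheme at all scales, including those far above the wavelength $1/\sigma$.

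### 5.2. Case studies

*Case I: Planar domains.* Theorems 3.1(b) and 5.2 give a complete answer, for any number of boundary curves.

**Corollary 5.1.** *A bounded planar domain with $C^\infty$ boundary satisfies* (1.1) *if and only if its boundary is real analytic.*

*Case II: A ball with a small bump.* Deform a sphere by a nonzero $C^\infty$ normal displacement supported in a small cap. The resulting domain can be strictly convex and arbitrarily $C^\infty$-close to the ball. Its boundary is not analytic, so (1.1) fails. This gives counterexamples in every dimension.

*Remark 5.1.* We do not decide the lower bound for analytic boundaries when $d\ge3$. Nor do we treat the upper bound for general Riemannian metrics, or the nodal sets of the traces $u|_\Gamma$.

## 6. An example: rippled shores

In this section $\Omega\subset\mathbb R^2$ is simply connected.

**Theorem 6.1.** (a) *For every such $\Omega$ with $C^\infty$ boundary, $|Z(u_j)|/\log\sigma_j\to\infty$.*

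(b) *Let $\omega(t)\to\infty$ as $t\to\infty$. Every such $\Omega$ can be approximated in $C^\infty$ by smooth domains for which, for infinitely many $j$,*
$$|Z(u_j)|\le\omega(\sigma_j)\log\sigma_j\qquad\text{and}\qquad Z(u_j)\subset\Big\{\rho\le\frac{\omega(\sigma_j)\log\sigma_j}{\sigma_j}\Big\}.$$

To describe the construction, dilate $\Omega$ so that $\Gamma$ has length $2\pi$. Let $f:\mathbb D\to\Omega$ be conformal; it is a smooth diffeomorphism of the closures. Put
$$g(\theta)=|f'(e^{i\theta})|,\qquad s(\theta)=\int_0^\theta g,\qquad e_n=e^{ins}.$$
Under $f$, the operator $\Lambda$ becomes $g^{-1}|D|$, where $D=-i\partial_\theta$. It acts in $L^2(g\,d\theta/2\pi)$, and the $e_n$ form an orthonormal basis of this space. We write $\|\cdot\|$ for its norm.

Eigenfunctions are classically known to be nearly trigonometric in arc length [20]. We need a uniform version of this fact.

**Lemma 6.1.** *Let $\|u\|=1$ and $|\sigma-k|\le1/2$, with $k$ a large integer. Let $u^0$ be the projection of $u$ onto $\operatorname{span}\{e_k,e_{-k}\}$. Then*
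$$|\sigma-k|+k^{-1}\|u-u^0\|_{H^1}\le C\|(\Lambda-k)e_k\|.$$
*The constant, and the threshold for $k$, depend only on $\|g\|_{C^3}$ and $\min g$.*

The domains in Theorem 6.1(b) are obtained by adding ripples to $g$. A ripple of relative size $\varepsilon$ and frequency $k$ adds a *constant* of order $\varepsilon$ to an eigenfunction of frequency $k$. This constant dominates outside a collar of width about $k^{-1}\log(1/\varepsilon)$.

## 7. Proofs

### 7.1. Proof of Theorem 4.1

Theorem 3.1(a) and (2.1) give (i)$\Rightarrow$(iii)$\Rightarrow$(ii). Assume (ii), and put $V_m=(1+\Lambda)^mP$. By (2.2), Weyl's law and (2.1),
$$\|V_m\|_{C^{1,\alpha}}\le C^{m+1}m!,\qquad m\ge0. \tag{7.1}$$

*Step 1: Dependence on the boundary.* For small $\epsilon>0$, the level set $\Sigma=\{G=\epsilon\}$ is a compact real-analytic hypersurface that is $C^\infty$-close to $\Gamma$. Let $n$ be its outer unit normal. Then $\Gamma$ is parametrized by
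$$\iota_0(y)=y+\eta(y)n(y),\qquad y\in\Sigma,$$
with $\eta\in C^\infty(\Sigma)$ and $n\cdot\nu>0$. It suffices to show that $\eta$ is analytic. We identify functions on $\Gamma$ and on $\Sigma$ through $\iota_0$.

Every $\iota$ near $\iota_0$ in $C^{2,\alpha}(\Sigma;\mathbb R^d)$ parametrizes the boundary of a domain containing $x_0$. Let $\Lambda[\iota]\in\mathcal L(C^{2,\alpha},C^{1,\alpha})$ and $P[\iota]\in C^{1,\alpha}$ be its Dirichlet-to-Neumann operator and Poisson kernel, pulled back by $\iota$.

Both depend real analytically on $\iota$. Indeed, a bounded linear extension of $\iota-\iota_0$ to $\overline\Omega$, added to the identity, is a diffeomorphism onto the new closed domain. The pulled-back Laplacian and normal depend analytically on $\iota$, and hence so does the inverse of the Dirichlet problem in Hölder spaces. The Green function is the fundamental solution minus the harmonic extension of its boundary values, and these values are also analytic in $\iota$.

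We compute the derivative of $P[\iota]$ at $\iota_0$ in a direction $hn$. By Hadamard's formula, the variation of $G$ is the harmonic function with boundary values $wh$, where $w=P\,n\cdot\nu>0$. Differentiating $|\nabla G|\circ\iota$ shows that the derivative is
$$h\mapsto-\Lambda(wh)+(n\cdot\nabla|\nabla G|)\,h. \tag{7.2}$$
For a large constant $a$, the operator $a\cdot\mathrm{Id}$ minus (7.2) has the form $(\Lambda+\tilde w)\circ w$ with $\tilde w>0$. It is therefore an isomorphism of $C^{2,\alpha}$ onto $C^{1,\alpha}$.

*Step 2: A system of differential equations.* For $\xi\in\mathbb R^d$ with $|\xi|\le1$, let $X=X_\xi$ be the tangential projection of the constant field $\xi$ on $\Sigma$. Its flow $\varphi_t(y)$ is an analytic function of $(t\xi,y)$. Put
$$\iota(t,\zeta)=\varphi_t+\zeta\,(n\circ\varphi_t),\qquad p(t,\zeta)=P[\iota(t,\zeta)].$$
These maps are analytic near $(0,\eta)\in\mathbb R\times C^{2,\alpha}$, with bounds uniform in $\xi$.

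The curves $\eta_t=\eta\circ\varphi_t$ and $V_{m,t}=V_m\circ\varphi_t$ are $C^\infty$ in every Hölder space, and $\iota(t,\eta_t)=\iota_0\circ\varphi_t$ parametrizes the same boundary $\Gamma$. Consequently
$$p(t,\eta_t)=V_{0,t},\qquad \big(1+\Lambda[\iota(t,\eta_t)]\big)V_{m,t}=V_{m+1,t}.$$
Since $\partial_tV_{m,t}=XV_{m,t}$, the second relation gives
$$\partial_tV_{m,t}=\mathcal A(t,\eta_t)V_{m+1,t},\qquad \mathcal A(t,\zeta)=X\big(1+\Lambda[\iota(t,\zeta)]\big)^{-1}. \tag{7.3}$$
The inverse gains the derivative that $X$ loses. Thus $\mathcal A$ is analytic with values in the *bounded* operators on $C^{1,\alpha}$.

Differentiating the first relation and using $\partial_t\eta_t=X\eta_t$, we find
$$(a-D_\zeta p)\,\partial_t\eta_t=aX\eta_t+\partial_tp-\mathcal AV_{1,t}.$$
By Step 1, the operator on the left is invertible near $(0,\eta)$. Hence
$$\partial_t\eta_t=\mathcal B(t,\eta_t)+\mathcal C(t,\eta_t)V_{1,t}, \tag{7.4}$$
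where $\mathcal B$ and $\mathcal C$ are analytic, with values in $C^{2,\alpha}$ and $\mathcal L(C^{1,\alpha},C^{2,\alpha})$ respectively.

*Step 3: Majorants.* Consider the formal series
$$r(t)=\sum_{k\ge1}\|X^k\eta\|_{C^{2,\alpha}}\frac{t^k}{k!},\qquad v_m(t)=\sum_{k\ge0}\|X^kV_m\|_{C^{1,\alpha}}\frac{t^k}{k!},$$
and write $\ll$ for coefficientwise majorization. Let $F(t)=C/(1-Ct)$, with $C$ large and independent of $\xi$. By analyticity, $F(t+r(t))$ majorizes the norms of the Taylor coefficients of $\mathcal A,\mathcal B,\mathcal C$ along $(t,\eta_t)$. So (7.1), (7.3) and (7.4) yield
$$v_m(0)\le F^{(m)}(0),\qquad v_m'\ll F(t+r)\,v_{m+1},\qquad r'\ll F(t+r)(1+v_1).$$
Let $(S,R)$ be the analytic solution of
$$S'=F(t+R),\qquad R'=F(t+R)\big(1+F'(S)\big),\qquad S(0)=R(0)=0.$$
Induction on the order of the coefficient, for all $m$ at once, gives $v_m\ll F^{(m)}(S)$ and $r\ll R$. Therefore $\sup_\Sigma|X_\xi^k\eta|\le C^{k+1}k!$ for $|\xi|\le1$.

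By Taylor's formula with remainder, for small $\xi$ and each $y\in\Sigma$,
$$\eta\big(\exp(X_\xi)y\big)=\sum_{k\ge0}\frac{X_\xi^k\eta(y)}{k!}.$$
The $k$-th term is a homogeneous polynomial of degree $k$ in $\xi$, bounded by $C(C|\xi|)^k$. By polarization, a bound of the same form holds for complex $\xi$, so the sum is analytic near $0$. Since $\xi\mapsto\exp(X_\xi)y$ is an analytic submersion at $0$, the function $\eta$ is analytic near $y$. $\square$

### 7.2. Proof of Proposition 4.1

Use coordinates $y=(y',y_d)$, where $y'$ are geodesic normal coordinates of $\pi(\cdot)$ on $\Gamma$ centered at $x$, and $y_d=\rho$. Then
$$\operatorname{div}(A\nabla u)=0\quad(y_d>0),\qquad -A_{dd}\,\partial_du=\sigma wu\quad(y_d=0).$$
Here $A$ is symmetric, $A(0)=\mathrm{Id}$, $A_{id}=0$ for $i<d$, and $w>0$. These coefficients are smooth, uniformly in $x$.

Put $\mu=Ay\cdot y/|y|^2$ and $W=Ay/\mu$. The field $W$ is tangent to $\{y_d=0\}$, and
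$$W\cdot y=|y|^2,\qquad D W=\mathrm{Id}+O(|y|),\qquad \mu=1+O(|y|),\qquad W\mu=O(|y|).$$

Let $R_1=32R$ and $a=2+C_1\sigma R_1$, with $C_1$ to be chosen. For $0<t\le R_1$, let $\phi=t^2-|y|^2$. Write $\int$ for integration over the half-ball of radius $t$, and $\int'$ for integration over its flat face. Define
$$H=\int\mu u^2\phi^{a-1},\qquad J=\int\mu(Wu)^2\phi^{a-1},$$
$$E=\int (A\nabla u\cdot\nabla u)\,\phi^a,\qquad T=\sigma\int' wu^2\phi^a,\qquad I=E-T.$$
Integration by parts gives $I=2a\int\mu u\,(Wu)\,\phi^{a-1}$. Hence $I^2\le4a^2HJ$.

Since $W\phi=-2|y|^2$, we have, for $p\ge1$,
$$t\frac{d}{dt}\int f\phi^p=\int\big(2pf+\operatorname{div}(fW)\big)\phi^p,$$
and likewise on the flat face. We also use Rellich's identity
$$\operatorname{div}\big((A\nabla u\cdot\nabla u)W\big)=2\operatorname{div}\big((Wu)A\nabla u\big)+(d-2+O(|y|))\,A\nabla u\cdot\nabla u.$$
With $k=2a+d-2$, these give
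$$\begin{aligned}
tH'&=(k+O(t))H+I/a,\\
tE'&=(k+O(t))E+4aJ+2\sigma\textstyle\int' wu(Wu)\phi^a,\\
tT'&=(k+1+O(t))T+2\sigma\textstyle\int' wu(Wu)\phi^a,
\end{aligned}$$
where the error terms are uniform in $a$. The last integrals cancel in $I'$. Using $I^2\le4a^2HJ$, we obtain
$$\Big(\frac IH\Big)'\ge-\frac{T}{tH}-C\,\frac{E+T}{H}. \tag{7.5}$$

Next, integrating $\partial_d(u^2\phi^a)$ shows that
$$T\le C\sigma t\big(\sqrt{EH}+aH\big)\le\frac{C\sigma t}{a}(E+a^2H)\le\frac{t}{2R_1}(E+a^2H),$$
provided $C_1$ is large. Thus $Y=I/H+a^2$ satisfies $Y\ge\frac12(E/H+a^2)$, and (7.5) becomes $Y'\ge-CY/R_1$. It follows that
$$Y(t)\le CY(t'),\qquad 0<t\le t'\le R_1. \tag{7.6}$$

Finally, $\widetilde H=t^{-k}H$ satisfies $t\widetilde H'/\widetilde H=Y/a-a+O(1)$. By (3.3),
$$e^{-Ca}\,m(x,t/8)^2\le\widetilde H(t)\le C\,m(x,2t)^2.$$
Integrate the logarithmic derivative of $\widetilde H$ over $[r/2,16r]$ and over $[16R,32R]$, and use (7.6). This gives
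$$\log\frac{m(x,2r)}{m(x,r)}\le C\Big(a+\frac{Y(16R)}a\Big)\le C\Big(a+\log\frac{m(x,64R)}{m(x,R)}\Big).\qquad\square$$

### 7.3. Proofs of Proposition 4.2 and Corollary 4.1

Rescale so that $x=0$ and $\ell=1$. The boundary condition becomes $\partial_\nu u=su$ with $s=\sigma\ell$, and the rescaled boundaries are uniformly smooth. Put
$$M=m(0,1),\qquad q=|\pi(\cdot)|^2,\qquad \kappa=1/100,\qquad c_1=\kappa/10.$$
Take a cutoff $\chi=\chi_1(\rho)\chi_2(q)$ equal to $1$ on $\{\rho\le\kappa,\ q\le8\kappa\}$ and supported in $\{\rho<2\kappa,\ q<16\kappa\}\subset B(0,1/2)$. Since $\partial_\nu q=0$, the function $\chi u$ satisfies the same boundary condition as $u$.

We use the two weights $\phi_\pm=e^{\lambda\psi_\pm}$, where
$$\psi_+=2\rho-q,\qquad \psi_-=-\rho-q.$$
They agree on $\Gamma$, and $|\nabla\psi_\pm|\ge1$.

Let $\phi=e^{\lambda\psi}$ be either weight. Put $v=e^{\tau\phi}\chi u$, $\mu=\lambda^2\phi|\nabla\psi|^2$ and $h=\Delta\phi+\mu$. Then
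$$e^{\tau\phi}\Delta(\chi u)=S_1+S_2+\tau\mu v,$$
where
$$S_1=\Delta v+\tau^2|\nabla\phi|^2v,\qquad S_2=-2\tau\nabla\phi\cdot\nabla v-\tau hv.$$
Integration by parts gives
$$\begin{aligned}
\int S_1S_2={}&\tau\int\big(2D^2\phi(\nabla v,\nabla v)+\mu|\nabla v|^2+v\nabla h\cdot\nabla v\big)\\
&+\tau^3\int\big(2D^2\phi(\nabla\phi,\nabla\phi)-\mu|\nabla\phi|^2\big)v^2+\tau\int_\Gamma\mathcal Q,
\end{aligned}$$
where, with $\nabla_T$ the tangential gradient,
$$\mathcal Q=\phi_\nu\big(|\nabla_Tv|^2-v_\nu^2-\tau^2|\nabla\phi|^2v^2\big)-v_\nu\big(2\nabla_T\phi\cdot\nabla_Tv+hv\big).$$

Now $D^2\phi=\lambda^2\phi\,\nabla\psi\otimes\nabla\psi+\lambda\phi D^2\psi$. Fix $\lambda$ large. For large $\tau$, the interior terms are then at least $c\int(\tau^3v^2+\tau|\nabla v|^2)$. Since $4S_1S_2\le(S_1+S_2)^2$, we get
$$c\tau^3\int v_\pm^2+\tau\int_\Gamma\mathcal Q_\pm\le\int e^{2\tau\phi_\pm}|\Delta(\chi u)|^2,\qquad\tau\ge C. \tag{7.7}$$

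On $\Gamma$ we have $v_+=v_-=v$ and $v_\nu=(\tau\phi_\nu+s)v$. Moreover, $\partial_\nu\phi_+=-2p$ and $\partial_\nu\phi_-=p$, where $p=\lambda e^{-\lambda q}$. In the combination $\mathcal Q_++2\mathcal Q_-$, the terms containing $|\nabla_Tv|^2$ and $|\nabla_T\phi|^2$ cancel. Integrating the terms $v\nabla_Tv$ by parts, we find
$$\int_\Gamma(\mathcal Q_++2\mathcal Q_-)=\int_\Gamma\big(12\tau p^2(\tau p-s)+O(\tau+s)\big)v^2\ge0\qquad\text{for }\tau\ge C(1+s). \tag{7.8}$$

The function $\Delta(\chi u)$ is bounded by $C(1+s)M$, and it is supported in two regions.

- On $\{\kappa\le\rho\le2\kappa\}$ it is also bounded by $C\varepsilon_1$, and there $\psi_-\le-\kappa$ and $\psi_+\le4\kappa$.
- On the part of its support where $q\ge8\kappa$, we have $\psi_\pm\le-4\kappa$.

On the other hand, $\chi=1$ and $\psi_\pm\ge-\kappa/2$ on $B(0,2c_1)\cap\Omega$.

Put $a_0=e^{-\lambda\kappa}$, $a_1=e^{-\lambda\kappa/2}$ and $a_2=e^{4\lambda\kappa}$. Adding the two inequalities (7.7) with coefficients $1$ and $2$, and using (7.8), we obtain
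$$\|u\|_{L^2(B(0,2c_1)\cap\Omega)}\le C\big(\varepsilon e^{\tau(a_2-a_1)}+Me^{-\tau(a_1-a_0)}\big),\qquad\tau\ge C(1+s), \tag{7.9}$$
with $\varepsilon=\varepsilon_1$. Using only $\phi_-$, together with the bound $|\mathcal Q_-|\le C\tau^2e^{2\tau}\varepsilon_2^2$, gives (7.9) with $\varepsilon=\varepsilon_2$.

Take $\varepsilon=\min(\varepsilon_1,\varepsilon_2)\le M$ and
$$\tau=C(1+s)+\frac{\log(M/\varepsilon)}{a_2-a_0}.$$
(If $\varepsilon=0$, let $\tau\to\infty$.) Together with (3.3), this proves Proposition 4.2, with $\beta=(a_1-a_0)/(a_2-a_0)$.

For Corollary 4.1, normalize $\sup_\Omega|u|=1$. Apply Proposition 4.2 with $\ell=r_0$ at a boundary point where $|u|=1$. It yields a point with $\rho\ge c_1r_0$ at which $|u|\ge e^{-C\sigma}$. Chains of boundedly many applications of (3.1) then give $\sup_{B_0}|u|\ge e^{-C\sigma}$ and $m(x,r_0)\ge e^{-C\sigma}$ for all $x\in\Gamma$. Now use Proposition 4.1 with $R=r_0$. $\square$

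### 7.4. Proof of Proposition 5.1

Write $Z=Z(u)$.

**Lemma 7.1.** *There are an integer $K\ge64$ and a number $N_0\ge1$ such that the following hold for every boundary cube $Q$ of side $\ell$, with $N=N(Q)$.*

(a) *If $N>N_0(1+\sigma\ell)$, then one of the $K^{d-1}$ equal subcubes of $Q$ has index at most $N/2$.*

(b) $|Z\cap\widehat Q\cap\{\rho>\ell/K\}|\le C(N+\sigma\ell)\ell^{d-1}$.

(c) *If $\sigma\ell\le1$ and $N\le2N_0$, then $|Z\cap\widehat Q|\le C\ell^{d-1}$.*

**Proof.** Put $M=m(x_Q,b\ell)$. By the definition of $N$,
$$M\le e^{CN}m(x_Q,c_1\ell/4). \tag{7.10}$$

(a) Let $K=64^nb$, with $n$ to be chosen. In this part, $c$ and $C$ do not depend on $n$ or $N_0$.

Suppose that every subcube $q$ has index greater than $N/2$. Then there are $x_q'\in q$ and $r\le b\ell/K$ with $\log\big(m(x'_q,2r)/m(x'_q,r)\big)>N/2-1$. If $N_0$ is large, Proposition 4.1 gives
$$m(x'_q,R)\le e^{-cN}m(x'_q,64R),\qquad b\ell/K\le R\le\ell.$$
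Iterating $n$ times, we get $m(x'_q,b\ell/K)\le e^{-cnN}M$. The ball $B(x'_q,b\ell/K)$ contains the $\ell/K$-neighborhood of $q$. Hence, by (3.3),
$$|u|+\ell|\nabla u|\le C(K+\sigma\ell)e^{-cnN}M\quad\text{on }Q.$$
Apply Proposition 4.2 at $x_Q$ with radius $\ell/4$, and compare with (7.10). Since $1+\sigma\ell\le N$, the result is
$$cnN\le CN+\log K.$$
Choose $n$ with $cn\ge C+1$, and then $N_0>\log K$. This gives a contradiction.

(b) By (7.10) and Proposition 4.2 with radius $\ell$, there is a point of $B(x_Q,\ell)$ with $\rho\ge c_1\ell$ at which $|u|\ge e^{-C(N+\sigma\ell)}M$. Cover $\widehat Q\cap\{\rho>\ell/K\}$ by boundedly many balls of radius $\ell/(8K)$ centered in this set. Join them to that point by chains of bounded length in $B(x_Q,b\ell)\cap\Omega$. By (3.1), each ball has $\sup|u|\ge e^{-C(N+\sigma\ell)}M$. Now apply (3.2).

(c) Otherwise there is a sequence of counterexamples with $|Z\cap\widehat Q|/\ell^{d-1}\to\infty$. Write $u/M$ in the coordinates given by the chart and $\rho$, rescaled so that $\widehat Q$ becomes the unit cube. By (3.3), a subsequence of these functions converges in $C^\infty$ on the doubled box. So do the rescaled coordinate maps, and the limit $v$ is harmonic in the limiting coordinates.

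The bound $N\le2N_0$ gives $m(x,r)\ge c(r/\ell)^CM$ for $x\in Q$ and $r\le\ell$. Thus $v$ has finite order of vanishing on the bottom face. In particular $v\not\equiv0$, so it has finite order at every point of the closed unit cube.

At such a point, the leading Taylor form of $v$, of degree $k$ say, is nonzero on $d$ linearly independent vectors. In a convex relative neighborhood, the $k$-th derivatives of the approximating functions along these vectors eventually have no zeros. By Rolle's theorem, each line in one of these directions meets the nodal set there at most $k$ times. The area formula, applied to the $d$ corresponding projections, bounds the nodal measure in this neighborhood. A finite covering gives a contradiction. $\square$

Subdivide the initial cubes repeatedly, so that generation $j$ has side $\ell_j=\ell_0K^{-j}$. Call a cube *stopped* if $\sigma\ell\le1$ and $N(Q)\le2N_0$. Call it *active* if neither it nor any ancestor is stopped. Let
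$$S_j=\sum_{Q\text{ active of generation }j}N(Q)\,\ell_j^{d-1}.$$
An active cube either satisfies the hypothesis of Lemma 7.1(a), or has $\sigma\ell>1$ and $N(Q)\le2N_0\sigma\ell$. Hence
$$S_{j+1}\le\theta S_j+C\sigma\ell_j,\qquad\theta=1-\tfrac12K^{1-d}\in(1/K,1). \tag{7.11}$$
Corollary 4.1 gives $S_0\le C\sigma$, and therefore $S_j\le C\sigma\theta^j$.

Choose $i$ with $\ell_{i+1}<\delta\le\ell_i$. Every point of $\Omega$ with $\rho\le\delta$ lies either in the box of a maximal stopped cube, or in $\widehat Q\cap\{\rho>\ell/K\}$ for an active cube $Q$ of generation at least $i$. The maximal stopped cubes within one initial cube have disjoint interiors. So Lemma 7.1(b), (c) and (7.11) give
$$|Z\cap\{\rho\le\delta\}|\le C+C\sum_{j\ge i}(S_j+\sigma\ell_j)\le C(1+S_i+\sigma\delta).$$
On the one hand, $S_i\le C\sigma\delta^\gamma$ with $\gamma=\log(1/\theta)/\log K$. On the other hand, Proposition 4.1 with $R=b\ell_i$ gives
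$$S_i\le C\Big(1+\sigma\delta+\sup_{x\in\Gamma}\log\frac1{m(x,\delta)}\Big).\qquad\square$$

### 7.5. Proofs of Theorems 5.1 and 5.2

Normalize $\sup_\Omega|u|=1$, and write $L=L(u)$. Cover $\{\rho>\delta\}$ by $O(\delta^{-d})$ balls of the form $B(x,\rho(x)/8)$ with $\rho(x)>\delta$. Each is joined to $B_0$ by a chain of $O(\log(1/\delta))$ balls. Every application of (3.1) multiplies $1+\log(1/\sup|u|)$ by at most a constant. Hence, on each ball of the cover, $\log(1/\sup|u|)\le C\delta^{-C}L$.

By (3.2) and Proposition 5.1, there is therefore a constant $p\ge1$ such that
$$|Z(u)|\le C\big(\sigma\delta^\gamma+L\delta^{-p}\big),\qquad0<\delta\le\ell_0.$$
Since $L\le C\sigma$, we may take $\delta=c(L/\sigma)^{1/(p+\gamma)}$. This proves Theorem 5.1, with $\vartheta=\gamma/(p+\gamma)$.

If $\Gamma$ is not analytic, Theorem 4.1 provides a subsequence along which $L(u_j)/\sigma_j\to0$. Theorem 5.2 follows. $\square$

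### 7.6. The planar example

Let $\Pi_\pm$ be the projections onto the positive and negative Fourier modes in $\theta$. We use two consequences of integration by parts.

First, for a fixed smooth $g$ and $c=\frac12\min g$, the Fourier coefficients of $e_k$ of index $n<ck$ are $O((k+|n|)^{-\infty})$. The sum of the moduli of all its coefficients is at most $C\|e_k\|_{H^1}\le Ck$. So its harmonic extension satisfies
$$|e_k(z)|\le Ck|z|^{ck}+O(k^{-\infty}). \tag{7.12}$$

Second, for $n\ge1$,
$$(\Lambda-n)e_n=2g^{-1}|D|\Pi_-e_n. \tag{7.13}$$
The norm of this function is $O(n^{-3/2})$, with a constant depending only on $\|g\|_{C^3}$ and $\min g$. For fixed smooth $g$ it is $O(n^{-\infty})$.

**Proof of Lemma 6.1.** Define $\Lambda_0e_n=|n|e_n$ and $\mathcal K=\Lambda-\Lambda_0$. By (7.13) and conjugation, $\mathcal K$ is a self-adjoint Hilbert–Schmidt operator.

Let $\mathcal R$ equal $(\sigma-\Lambda_0)^{-1}$ on $\{e_{\pm k}\}^\perp$, and $0$ on $e_{\pm k}$. Then $\|\mathcal R\|\le2$, and
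$$\|\mathcal{RK}\|^2\le\sum_{|n|\ne k}\frac{\|\mathcal Ke_n\|^2}{(\sigma-|n|)^2}\le\frac14$$
for large $k$. From $(\sigma-\Lambda_0)u=\mathcal Ku$ we get $u-u^0=\mathcal{RK}u$. Hence $\|u-u^0\|$, and then $\|\mathcal Ku\|$, are at most $C\|\mathcal Ke_k\|$. Projecting the same equation onto $\operatorname{span}\{e_{\pm k}\}$ and onto its complement bounds $|\sigma-k|$ and $\|\Lambda_0(u-u^0)\|$ as claimed. $\square$

**Proof of Theorem 6.1(a).** Work in $\mathbb D$, and let $F$ be holomorphic with $\operatorname{Re}F=u$ and $F(0)=u(0)$. Thus $F=u(0)+2\Pi_+u$ on the circle. By Lemma 6.1, $F=\sqrt2\,e^{i\varphi}e_k+O(k^{-\infty})$ uniformly there, for some real $\varphi$. By (7.12), $F=O(k^{-\infty})$ on $|z|\le1/2$.

Let $n(r)$ count the zeros of $F$ in $|z|<r$. Jensen's formula shows that
$$\frac1{\log k}\int_{1/2}^1n(r)\,\frac{dr}r\longrightarrow\infty.$$
By the argument principle, $u$ has at least $2n(r)$ zeros on almost every circle $|z|=r$. The nodal length is thus at least $2\int_{1/2}^1n(r)\,dr$, and $f$ changes lengths by a bounded factor. $\square$

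**Proof of Theorem 6.1(b).** Let $\mathcal G$ be the Baire space of smooth positive $g$ with integral $2\pi$. The function $\log g$ determines $\log f'$ up to an imaginary constant, and $f$ remains an embedding under small changes of $g$. So it suffices to prove the assertion for a dense set of $g$ near the given one.

Choose $\varpi(k)\to\infty$ such that $\varpi(k)\le\log k$ and $\varpi(k)^2\le\inf_{t\ge k-1}\omega(t)$ for large $k$. Put $t_k=\varpi(k)k^{-1}\log k$.

Let $\mathcal U_m$ consist of those $g$ for which some integer $k\ge m$ has the following properties:

- The numbers $k\pm\frac12$ are not eigenvalues, and the real spectral subspace $E_k$ of the interval between them has dimension two.
- With maxima taken over unit vectors $v\in E_k$,
$$\delta:=\max_v|v(0)|>k^{-\varpi(k)},\qquad\max_v\sup_{|z|\le1-t_k}|v(z)-v(0)|<\frac\delta4. \tag{7.14}$$

The set $\mathcal U_m$ is open, by the continuity of spectral projections.

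To prove that it is dense, fix $g_0\in\mathcal G$, with primitive $s_0$, and an integer $M\ge5$. Put
$$\varepsilon=k^{-M},\qquad g=g_0\,(1+\varepsilon\cos ks_0).$$
Then $g\in\mathcal G$, and $g\to g_0$ in $C^{M-1}$ as $k\to\infty$. Since $ks=ks_0+\varepsilon\sin ks_0$,
$$e_k=e^{iks_0}+\frac\varepsilon2\big(e^{2iks_0}-1\big)+O(\varepsilon^2), \tag{7.15}$$
where the remainder is $O(k\varepsilon^2)$ in $H^1$.

By (7.13) and the coefficient estimate for $g_0$, we have $\|(\Lambda-k)e_{\pm k}\|=O(k\varepsilon^2)$. The spectral theorem gives $\dim E_k\ge2$. Lemma 6.1 excludes the eigenvalues $k\pm\frac12$ and gives $\dim E_k\le2$. It also shows that the unit vectors of $E_k$ are, up to uniform errors $o(\varepsilon)$, the functions $\sqrt2\cos(ks+\varphi)$, with every $\varphi$ occurring.

By (7.15), and by (7.12) applied to $g_0$, their harmonic extensions equal
$$-\frac{\varepsilon}{\sqrt2}\cos\varphi+o(\varepsilon)\qquad\text{on }|z|\le1-t_k.$$
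Thus (7.14) holds for large $k$. Since $M$ is arbitrary, $\mathcal U_m$ is dense.

By Baire's theorem, $\bigcap_m\mathcal U_m$ is dense. Take $g$ in this intersection, and one of the infinitely many corresponding $k$. Any orthonormal basis of eigenfunctions of $E_k$ contains a member $u$ with $|u(0)|\ge\delta/\sqrt2$. By (7.14),
$$|u|\ge\tfrac13k^{-\varpi(k)}\qquad\text{on }|z|\le1-t_k,$$
while $\sup|u|\le C$ by Lemma 6.1.

Transferred to $\Omega$, the nodal set therefore lies in $\{\rho\le Ct_k\}$, and $m(x,Ct_k)\ge\frac13k^{-\varpi(k)}$ for all $x\in\Gamma$. Proposition 5.1 now gives
$$|Z(u)|\le C\varpi(k)\log k.$$
For large $k$, the choice of $\varpi$ yields both assertions. $\square$
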